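\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Cov}{Cov}

\title{Complex Lines and Subspaces with Fixed Angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a set of lines in $\C^d$ in which any two lines form one of $k$ given angles. The absolute bound of Delsarte, Goethals and Seidel allows such a set to have order $d^{2k}$ members. For real lines, the order is known to drop to $d^k$ when the angles do not depend on $d$. For complex lines, the corresponding statement has been available only for $k=1$.

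We prove it for every $k$: there are at most $(4^k/k!+o(1))d^k$ lines. The exponent is optimal, and the constant is optimal up to a factor $2^k$. The order $d^k$ can be reached only when the angles satisfy explicit integrality conditions, and for two angles these conditions are also sufficient.

The result extends to quaternionic lines and to $r$-dimensional subspaces with $k$ prescribed lists of principal angles. We also obtain the bound $O(d^k)$, for every $r$, for subspaces with $k$ fixed Fubini--Study distances below $\pi/2$.
\end{abstract}

\section{Introduction}\label{sec:intro}
Consider unit vectors $x_1,\ldots,x_N\in\C^d$ such that
\begin{equation}\label{model}
|x_i^*x_l|\in\{\alpha_1,\ldots,\alpha_k\}\quad\text{for all } i\neq l,\qquad 0\le\alpha_1<\cdots<\alpha_k<1 .
\end{equation}
They span a system of \emph{$k$-angular lines}. Equiangular lines and mutually unbiased bases are the best known examples. Delsarte, Goethals and Seidel \cite{DGS} proved that $N\le\binom{d+k-1}{k}^2$, which has order $d^{2k}$; their exponent is $2k-1$ when $\alpha_1=0$.

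We study the \emph{fixed-angle regime}, where $\alpha_1,\ldots,\alpha_k$ stay constant and $d\to\infty$. For real lines, Balla, Dr\"axler, Keevash and Sudakov \cite{BDKS} showed that $N=O(d^k)$ in this regime, confirming a conjecture of Bukh \cite{Bukh}; see also \cite{KS}. For complex lines, Balla \cite{Balla} proved a linear bound when $k=1$. We know of no general improvement on the exponent of \cite{DGS} when $k\ge2$.

Two obstacles prevent the real argument from carrying over.
\begin{itemize}
\item Real inner products take at most $2k$ values, so Ramsey's theorem applies to them. Complex inner products range over $k$ circles.
\item Nearby points of a circle cannot be treated as equal. Phases of size $d^{-1/2}$ can change the rank of the Gram matrix by a constant factor.
\end{itemize}

We deal with both by working with means of subfamilies. We align the phases with the mean and subtract the mean. The residual vectors must then have many large correlations, and we count these locally, in subfamilies with a longer mean. The paper makes the following contributions.
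\begin{itemize}
\item \emph{(The optimal exponent).} Under \eqref{model}, $N\le(4^k/k!+o(1))d^k$.
\item \emph{(Integrality).} Put $\alpha_{k+1}=1$. Then $N=o(d^k)$ unless each ratio $(1-\alpha_j)/(\alpha_{j+1}-\alpha_j)$ is an integer. For $k=2$ this identifies exactly the angles with quadratic growth.
\item \emph{(Extensions to subspaces).} The exponent $k$ persists for subspaces of any fixed dimension over the reals, the complex numbers and the quaternions. We also solve the fixed-distance case of a problem of Balla and Sudakov \cite{BS} on the Fubini--Study distance.
\end{itemize}

\subsection{Two illustrating examples}\label{subsec:ex}
The first example shows where the exponent $k$ comes from, and the second shows what is new over $\C$.

\medskip\noindent\textbf{Example 1} (\emph{Signed subsets}). Let $e_0,\ldots,e_{d-1}$ be orthonormal, and take all vectors
\[
(2k+1)^{-1/2}\Big(e_0+\sqrt2\sum_{i\in I}\pm e_i\Big),\qquad I\subset\{1,\ldots,d-1\},\quad |I|=k .
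\]
Two distinct vectors have inner product $(1+2t)/(2k+1)$ for an integer $-k\le t\le k-1$. This gives $2^k\binom{d-1}{k}$ lines with $\alpha_j=(2j-1)/(2k+1)$; the case $k=2$ appears in \cite{GS}. If we prescribe $j-1$ signed elements of $I$, about $(2d)^{k+1-j}/(k+1-j)!$ vectors remain, and their mean has squared length $\alpha_j$. Thus the size drops by a factor of order $d$ each time the mean climbs one level. We will show that it never needs to drop by more.

\medskip\noindent\textbf{Example 2} (\emph{Small phases}). Let $S$ be a real skew-symmetric $N\times N$ matrix with entries $\pm1$ off the diagonal and $S^2=-(N-1)I$. Such matrices are a standard source of complex equiangular lines \cite{Renes}. Given $\alpha\in(0,1)$ and large $N$, choose $x,y>0$ with $x^2+y^2=\alpha^2$ and $y\sqrt{N-1}=1-x$. With $J$ the all-ones matrix,
\[
xJ+(1-x)I+\mathrm{i}\,yS
\]
is a Gram matrix of rank at most $N/2+1$, and its off-diagonal entries have modulus $\alpha$. They differ from $\alpha$ by only $O(N^{-1/2})$, but rounding them to $\alpha$ produces a matrix of rank $N$. Their \emph{real} parts, however, differ from $\alpha$ by $O(N^{-1})$. The real part feels small phases only at second order, and for this reason our rank argument is applied to the real part.

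\subsection{Comparison of bounds}
Table~\ref{tb} compares our bounds with earlier ones when all the prescribed cosines are positive. The earlier Fubini--Study bounds come from applying the results for lines after the Pl\"ucker embedding, as in \cite{BS}. The row for real lines is a by-product of the proof.

\begin{table}[h]
\centering
\caption{Leading terms of upper bounds for $k\ge2$ fixed values.}\label{tb}
\begin{tabular}{l|c|c}
\hline
Setting & Earlier & This paper\\
\hline
Lines in $\C^d$ & $d^{2k}/(k!)^2$ \cite{DGS} & $4^kd^k/k!$\\
Lines in $\R^d$ & $2^{k+1}(k-1)!\,d^k$ \cite{BDKS} & $2^kd^k/k!$\\
$r$-subspaces of $\C^d$, Fubini--Study & $O(d^{2rk})$ \cite{DGS} & $O(d^k)$\\
$r$-subspaces of $\R^d$, Fubini--Study & $O(d^{rk})$ \cite{BDKS} & $O(d^k)$\\
\hline
\end{tabular}
\end{table}

\subsection{Connections}
For one fixed real angle, the asymptotic answer was found by Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ}. For one fixed complex angle, Balla's bound \cite{Balla} is $(1+\alpha)d/\alpha+O(1)$. Roy and Suda \cite{RS} study complex codes in which the inner products themselves take finitely many values, a stronger requirement than \eqref{model}. Polynomial-method bounds for subspaces, which do not require the distances to be fixed, are given in \cite{Roy,BS,WY}.

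Our bound is a product over levels and comes with divisibility conditions. In this it resembles the theorem of Deza, Erd\H{o}s and Frankl \cite{DEF} on set systems with prescribed intersections, with means of subfamilies in the role of sunflower kernels. From \cite{BDKS} we take the plan of removing a common component, bounding degrees and using the trace--rank inequality. The alignment of phases is that of generalized Procrustes analysis \cite{Gower}. Lemma~\ref{lem:part} is an energy increment argument of the kind used for regularity lemmas \cite{FK}.

\subsection{Content and notations}
Section~\ref{sec:main} states the results and reduces the main theorem to three lemmas. Section~\ref{sec:disc} describes what remains open. The proofs are in Section~\ref{sec:proofs} and the appendix.

The symbol $\F$ stands for $\R$, $\C$ or the quaternions, and $m=\dim_\R\F\in\{1,2,4\}$. Scalars act on the right. We write $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_*$ for the sum of the singular values. We regard $\F^{d\times r}$ as a real Euclidean space of dimension $mrd$, with
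\[
\ip{A}{B}=r^{-1}\re\tr(A^*B),\qquad |A|^2=\ip{A}{A}.
\]
Covariance operators refer to this real structure, and $\lambda_{\max}$ is the top eigenvalue. For a probability vector $\mu$, $\|\mu\|^2=\sum_i\mu_i^2$. Pairs are ordered and include the diagonal, unless we call their members distinct.

\section{Asymptotic analysis}\label{sec:main}
Section~\ref{subsec:assump} sets up a model that covers lines and subspaces together, and Section~\ref{subsec:results} gives the results. Two tools are stated in Section~\ref{subsec:tools}, and the induction is carried out in Section~\ref{subsec:induct}.

\subsection{Assumptions}\label{subsec:assump}
A \emph{frame} of an $r$-dimensional subspace of $\F^d$ is a matrix $X\in\F^{d\times r}$ whose columns are an orthonormal basis of it. Thus $|X|=1$, and the other frames are $XO$ with $O$ unitary. The cosines of the principal angles between two subspaces are the singular values of $X^*X'$. For arbitrary $A,B\in\F^{d\times r}$ define the \emph{affinity}
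\[
a(A,B)=r^{-1}\|A^*B\|_*=\max_{O\text{ unitary}}\ip{AO}{B}.
\]
We have $\ip AB\le a(A,B)$, with equality exactly when $A^*B$ is Hermitian positive semidefinite. For two subspaces the affinity is the average principal cosine. For two lines it is $|x^*x'|$.

Fix $\F$, $r$, a number $\sigma\in(0,1]$, and levels $0\le\alpha_1<\cdots<\alpha_k<\alpha_{k+1}=1$. A \emph{family} is a set of $r$-dimensional subspaces such that, for any two distinct members,
\begin{itemize}
\item[(A1)] the affinity lies in $\{\alpha_1,\ldots,\alpha_k\}$;
\item[(A2)] every nonzero principal cosine is at least $\sigma$.
\end{itemize}
Frames of distinct members satisfy $|X-X'|^2\ge2-2\alpha_k$, so families are finite. Put
\[
q_j=\frac{1-\alpha_j}{\alpha_{j+1}-\alpha_j},\qquad 1\le j\le k .
\]
Level $j$ is \emph{admissible} if $q_j$ is an integer and $q_j\ge k+1-j$. Level $k$ is always admissible, since $q_k=1$.

\subsection{Main result: the size of a family}\label{subsec:results}

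\begin{theorem}[Size of a family]\label{thm:main}
Let $N(d)$ be the largest size of a family in $\F^d$. If all levels are admissible, then as $d\to\infty$,
\[
N(d)\le(1+o(1))\frac{(2mrd)^k}{q_1q_2\cdots q_k}.
\]
Otherwise $N(d)=o(d^k)$. In both cases $N(d)\le(1+o(1))(2mrd)^k/k!$.
\end{theorem}

For lines, (A2) follows from (A1), and we obtain the bound announced in Section~\ref{sec:intro}.

\begin{cor}[Complex lines]\label{cor:lines}
For any $k$ fixed angles, there are at most $(4^k/k!+o(1))d^k$ lines in $\C^d$ with these angles. For suitable angles there are $(2^k/k!+o(1))d^k$ such lines.
\end{cor}

With two angles, admissibility is also sufficient for the top order of growth.

\begin{cor}[Two angles]\label{cor:two}
Fix $0\le\alpha<\beta<1$. The largest number of lines in $\F^d$ with cosines in $\{\alpha,\beta\}$ is $\Theta(d^2)$ if $(1-\alpha)/(\beta-\alpha)$ is an integer, and is $o(d^2)$ otherwise.
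\end{cor}

\begin{cor}[Prescribed principal angles]\label{cor:sub}
Fix $k$ lists of $r$ principal angles. A set of $r$-dimensional subspaces of $\F^d$ in which any two distinct members realize one of these lists has at most $(1+o(1))(2mrd)^k/k!$ members.
\end{cor}

\noindent\textbf{Remark.} Condition (A2) cannot be omitted. For a prime $p$, take $p+1$ mutually unbiased bases of $\C^p$ \cite{WF}, and unit vectors $f_0,\ldots,f_p\in\C^{p+1}$ with pairwise inner products $1-p^{-1/2}$. For each vector $g$ of the $b$-th basis, form the plane spanned by $(f_b,0)$ and $(0,g)$. These $p(p+1)$ planes in $\C^{2p+1}$ have the single affinity $1/2$.

\medskip
The Fubini--Study distance between two real or complex subspaces is $\arccos|\det(X^*X')|$. Balla and Sudakov \cite{BS} asked for the order of magnitude of the largest equidistant set. The next theorem gives it for every fixed distance.

\begin{theorem}[Fubini--Study distances]\label{thm:FS}
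Let $\F\in\{\R,\C\}$, and fix $r$ and $k$ distances in $(0,\pi/2)$. A set of $r$-dimensional subspaces of $\F^d$ with only these Fubini--Study distances has $O(d^k)$ members, and this order is attained for suitable distances. The largest equidistant set with a fixed distance $\rho$ has size $\Theta(d)$ if $0<\rho<\pi/2$, and size $\binom dr$ if $\rho=\pi/2$.
\end{theorem}

\subsection{Two tools}\label{subsec:tools}
The first lemma is a matrix version of the observation in Example 2. It is the only place where (A2) is needed.

\begin{lemma}[Phases act at second order]\label{lem:phase}
Let $B\in\F^{r\times r}$ have all its singular values in $\{0\}\cup[\sigma,1]$. Put $\tau=\|B\|_*-\re\tr B$ and $B_-=(B-B^*)/2$. If $\tau\le\sigma^2/8$, then $\tau\le8\sigma^{-1}\|B_-\|_F^2$.
\end{lemma}

The second lemma takes the place of Ramsey's theorem.

\begin{lemma}[Splitting along principal components]\label{lem:part}
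Let $h$ map a finite probability space $(\Omega,\mu)$ into the unit ball of a Euclidean space, and let $\eps>0$. There is a partition of $\Omega$ into at most $2^{4/\eps^2}$ cells $Z$ such that $\sum_Z\mu(Z)\,\lambda_{\max}(\Cov(h\mid Z))\le\eps$.
\end{lemma}

We also record how matrix products are controlled by real inner products. Let $\mathcal E$ be the standard real basis of $\F^{r\times r}$, which has $mr^2$ elements. Each map $A\mapsto AE$ with $E\in\mathcal E$ is a contraction, and
\begin{equation}\label{coord}
\|A^*B\|_F^2=r^2\sum_{E\in\mathcal E}\ip{AE}{B}^2 .
\end{equation}
In particular, for a centered random matrix $W$ and a fixed $B$ with $|B|\le1$,
\begin{equation}\label{cov}
\E\|W^*B\|_F^2\le mr^4\,\lambda_{\max}(\Cov W).
\end{equation}
Finally, $|a(A,B)-a(A',B')|\le\|A^*B-A'^*B'\|_F$.

\subsection{Proof of Theorem~\ref{thm:main}}\label{subsec:induct}
Given frames $X_1,\ldots,X_N$ with mean $C$, put $W_i=X_i-C$, and let $R$ be the $N\times N$ matrix with entries $\ip{W_i}{W_l}$. Call a family a \emph{$D$-family} if
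\begin{equation}\label{effdim}
(\tr R)^2\le D\,\|R\|_F^2\qquad\text{for every subfamily and every choice of frames.}
\end{equation}
Since $R$ has rank at most $mrd$, the Cauchy--Schwarz inequality for its eigenvalues shows that every family in $\F^d$ is a $D$-family with $D=mrd$. Smaller values of $D$ will be used for Theorem~\ref{thm:FS}.

From here on we consider sequences of $D$-families with $D\to\infty$, and $o(1)$ refers to such a sequence. An estimate that holds for every sequence holds uniformly, because it can be applied to the worst case at each index.

Fix constants $\theta_1,\ldots,\theta_k>0$ and define
\[
n_{k+2}=0,\qquad n_{k+1}=1,\qquad n_j=2\theta_jD\,n_{j+1}\quad(1\le j\le k).
\]
Set $\alpha_{k+2}=2$. The induction alternates between two statements, each made for every sequence of $D$-families.
\begin{itemize}
\item[$(\mathrm P_j)$] If $X,X'$ are drawn independently from any probability vector $\mu$ on the family, then
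\[
\PP\big(a(X,X')\ge\alpha_j\big)\le n_j\|\mu\|^2+o(1).
\]
\item[$(\mathrm M_j)$] If the members have frames whose mean has squared length at least $\alpha_j-o(1)$, then the family has at most $(1+o(1))n_j$ members.
\end{itemize}
The statements $(\mathrm P_{k+1})$ and $(\mathrm P_{k+2})$ are trivial. The following lemmas, for $1\le j\le k$, are proved in Section~\ref{sec:proofs}.

\begin{lemma}[One level costs one factor $D$]\label{lem:step}
Assume $(\mathrm P_{j+1})$ and $(\mathrm P_{j+2})$. Any sequence of families satisfying the hypothesis of $(\mathrm M_j)$ has size at most $(2/q_j+o(1))D\,n_{j+1}$.
\end{lemma}

\begin{lemma}[Integrality]\label{lem:int}
In Lemma~\ref{lem:step}, suppose also that $D=mrd$ and that level $j$ is not admissible. Then the size is $o(D\,n_{j+1})$.
\end{lemma}

\begin{lemma}[From means to pairs]\label{lem:pairs}
The statements $(\mathrm M_j)$ and $(\mathrm P_{j+1})$ together imply $(\mathrm P_j)$.
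\end{lemma}

Take $\theta_j=1/q_j$ for all $j$. Lemmas~\ref{lem:step} and~\ref{lem:pairs} give $(\mathrm M_j)$ and $(\mathrm P_j)$ for $j=k,k-1,\ldots,1$. Every pair has affinity at least $\alpha_1$, so $(\mathrm P_1)$ for the uniform measure on $N$ members reads $1\le n_1/N+o(1)$. Hence every $D$-family satisfies
\begin{equation}\label{general}
N\le(1+o(1))\frac{(2D)^k}{q_1\cdots q_k}.
\end{equation}
With $D=mrd$, this is the first claim of the theorem.

If level $j$ is not admissible, Lemma~\ref{lem:int} lets us run the same induction with $\theta_j$ replaced by any positive constant. This gives $N(d)=o(d^k)$. The last claim follows because $q_1\cdots q_k\ge k!$ when all levels are admissible. \qed

\section{Discussions}\label{sec:disc}
We have determined the largest order of growth of complex $k$-angular lines with fixed angles, but not the best constant. Corollary~\ref{cor:lines} places it between $2^k/k!$ and $4^k/k!$. Over $\R$, Theorem~\ref{thm:main} matches Example 1. The remaining question is therefore whether small phases, as in Example 2, can be exploited at several levels at once.

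Our estimates are qualitative, and we give no rate for the $o(1)$ terms. For inadmissible levels, the analogy with \cite{DEF} suggests that $o(d^k)$ can be improved to $O(d^{k-1})$; we have not proved this. The proof also needs the levels to be fixed. It says nothing about angles that vary with $d$, and so the problem of \cite{BS} remains open when one maximizes over all Fubini--Study distances.

\section{Proofs}\label{sec:proofs}

\subsection{Proof of Corollaries~\ref{cor:lines}--\ref{cor:sub}}
In each case only finitely many cosines occur, so (A2) holds for some $\sigma>0$. There are at most $k$ affinities between distinct members, and all are below $1$. The upper bounds now follow from Theorem~\ref{thm:main}. The lower bound in Corollary~\ref{cor:lines} is Example 1.

For the lower bound in Corollary~\ref{cor:two}, suppose that $q=(1-\alpha)/(\beta-\alpha)$ is an integer; then $q\ge2$. Take a maximal collection of $q$-subsets $I\subset\{1,\ldots,d-1\}$ in which any two share at most one element. Each $q$-set shares two or more elements with $O(d^{q-2})$ others, so the collection has $\Omega(d^2)$ members. The unit vectors $\sqrt\alpha\,e_0+\sqrt{\beta-\alpha}\sum_{i\in I}e_i$ have pairwise inner products $\alpha$ or $\beta$. \qed

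\subsection{Proof of Theorem~\ref{thm:FS}}
Let $0<\alpha_1<\cdots<\alpha_k<1$ be the cosines of the distances. The vector $v$ of $r\times r$ minors of a frame $X$ is a unit vector, and $v^*v'=\det(X^*X')$ by the Cauchy--Binet formula. These vectors therefore span a family of \emph{lines}, with levels $\alpha_j$ and $\sigma=\alpha_1$. By \eqref{general}, it suffices to show that this is a $D$-family with $D$ a constant multiple of $d$.

Choose coordinates in which one member is spanned by the first $r$ basis vectors. For any member, the top minor $\lambda$ satisfies $|\lambda|\ge\alpha_1$, so the member is the graph $\{(x,Zx)\}$ of a matrix $Z\in\F^{(d-r)\times r}$. Let $\pi$ be the projection onto the minors that use at most one row outside the first $r$. Its real rank is at most $mrd$. Up to fixed signs, $\pi v=(\lambda,\lambda Z)$, and in particular $\|Z\|_F\le1/\alpha_1$.

Take two distinct members, with any phases, and put $\delta=|\pi v-\pi v'|$. Then
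\[
\alpha_1\|Z-Z'\|_F\le\|\lambda Z-\lambda'Z'\|_F+|\lambda-\lambda'|\,\|Z'\|_F\le2\delta/\alpha_1 .
\]
A unit vector $(x,Zx)$ lies within $\|Z-Z'\|_F$ of $(x,Z'x)$. So the sine of the largest principal angle is at most $\|Z-Z'\|_F$. The cosine of that angle is at most $\alpha_k^{1/r}$, since the product of the $r$ cosines is at most $\alpha_k$. Hence
\[
\delta\ge\delta_0:=\tfrac12\alpha_1^2\big(1-\alpha_k^{2/r}\big)^{1/2}.
\]

Now take a subfamily of size $N\ge2$, and let $S=\sum_i\ip{W_i}{\cdot}\,W_i$. This operator has the same nonzero eigenvalues as $R$, and
\[
\tr(\pi S\pi)=\frac1{2N}\sum_{i,l}|\pi v_i-\pi v_l|^2\ge\frac{N\delta_0^2}{4}.
\]
Therefore $\|R\|_F^2\ge\|\pi S\pi\|_F^2\ge N^2\delta_0^4/(16mrd)$. As $\tr R\le N$, condition \eqref{effdim} holds with $D=16mrd/\delta_0^4$. It is trivial for $N=1$.

For the lower bounds, add a fixed orthogonal $(r-1)$-dimensional subspace to each line of a system in $\F^{d-r+1}$. The Fubini--Study distances are then the angles between the lines. Example 1 gives order $d^k$, and the Gram matrix $(1-\cos\rho)I+(\cos\rho)J$ gives $d-r+1$ equidistant members. When $\rho=\pi/2$ the vectors of minors are orthogonal, so there are at most $\binom dr$ members, and the coordinate subspaces attain this. \qed

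\subsection{Proof of Lemma~\ref{lem:step}}\label{subsec:step}
Write $\alpha=\alpha_j$, $\Delta=\alpha_{j+1}-\alpha_j$ and $n=n_{j+1}$. Let $\cY$ be the family and $N$ its size. If the conclusion fails along a subsequence, then on that subsequence $N\ge c_0Dn$ for a constant $c_0>0$. So we may assume this.

\medskip\noindent\emph{Step 1: alignment.}
We show that, after deleting $o(N)$ members and changing the frames, the mean $C$ satisfies
\begin{equation}\label{aligned}
X_i^*C\ \text{ is positive semidefinite for all } i,\qquad \max_i|\ip{X_i}{C}-\alpha|\to0 .
\end{equation}

Call a pair \emph{high} if its affinity exceeds $\alpha$. By $(\mathrm P_{j+1})$ and the hypothesis on the mean, there is a positive sequence $\eta\to0$ such that at most $\eta^2N^2$ pairs are high and $|\sum_iX_i|\ge(\sqrt\alpha-\eta)N$. Delete the members that have more than $\eta N$ high partners. There are at most $\eta N$ of them. Call the rest $\cY_1$.

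Among all subfamilies $\cY'\subset\cY_1$ and all choices of frames, with $\Sigma$ the sum of the frames, maximize
\[
\Psi=|\Sigma|-(\sqrt\alpha-\sqrt\eta)\,|\cY'| .
\]
The family $\cY_1$ with its original frames has $\Psi\ge(\sqrt\eta(1-\eta)-2\eta)N>0$. On the other hand, $|\Sigma|^2\le\alpha|\cY'|^2+\eta^2N^2$ for every choice, so $\Psi\le\sqrt\eta\,|\cY'|+\eta N$. Hence the maximizer has $|\cY'|\ge(1-\eta-3\sqrt\eta)N$. Let $C=\Sigma/|\cY'|$ be its mean.

Suppose $\Sigma\ne0$, and put $u=\Sigma/|\Sigma|$. Replacing $X_i$ by $X_iO$ increases $\Psi$ by at least $\ip{X_iO-X_i}{u}$. By maximality, $\ip{X_i}{C}=a(X_i,C)$, which is the first part of \eqref{aligned}. That part is trivial if $\Sigma=0$.

Since $X_i$ has at most $\eta N$ high partners, $\ip{X_i}{C}\le\alpha+o(1)$. If $\alpha=0$, the first part gives the matching lower bound. If $\alpha>0$, then $\Psi>0$ forces $\Sigma\neq0$. Deleting $X_i$ increases $\Psi$ by at least $\sqrt\alpha-\sqrt\eta-\ip{X_i}{u}$, so $\ip{X_i}{u}\ge\sqrt\alpha-\sqrt\eta$ for all $i$. Averaging gives $|C|\ge\sqrt\alpha-\sqrt\eta$, and hence $\ip{X_i}{C}\ge\alpha-o(1)$. This proves \eqref{aligned}.

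From now on $\cY$ and $N$ refer to the aligned family. Let $\Phi_{il}=\ip{X_i}{X_l}-\alpha$ and $H=I-J/N$. Since $HJ=0$, and by \eqref{aligned},
\begin{equation}\label{RPhi}
R=H\Phi H,\qquad \max_{i,l}|R_{il}-\Phi_{il}|\to0 .
\end{equation}
In particular $|W_i|^2=1-\alpha+o(1)$ uniformly in $i$.

\medskip\noindent\emph{Step 2: a one-sided Bessel inequality.}
We show that for each fixed $\eps>0$, uniformly over $|u|\le2$,
\begin{equation}\label{bessel}
\sum_{l:\ \ip{u}{W_l}>\eps}\ip{u}{W_l}^2\le\big(\Delta|u|^2+o(1)\big)\,n .
\end{equation}
For any probability vector $\mu$ on $\cY$, the relations \eqref{RPhi}, $(\mathrm P_{j+1})$, $(\mathrm P_{j+2})$ and $n_{j+2}=o(n)$ give
\begin{align*}
|\E_\mu W|^2&\le\E\,[a(X,X')-\alpha]+o(1)\\
&\le\Delta\,\PP(a\ge\alpha_{j+1})+\PP(a\ge\alpha_{j+2})+o(1)
\le(\Delta+o(1))\,n\|\mu\|^2+o(1).
\end{align*}
Assume the sum in \eqref{bessel} is nonempty. Over its range put $\lambda_l=\ip{u}{W_l}$, $\Lambda=\sum\lambda_l$ and $Q=\sum\lambda_l^2$, and take $\mu_l=\lambda_l/\Lambda$. Then
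\[
(Q/\Lambda)^2=\ip{u}{\E_\mu W}^2\le\big(\Delta|u|^2+o(1)\big)\,nQ/\Lambda^2+o(1).
\]
Since $Q/\Lambda>\eps$, the last term can be absorbed in the left side. This yields \eqref{bessel}.

\medskip\noindent\emph{Step 3: the Frobenius norm.}
Fix a small $\eps>0$ with $r\eps\le\sigma^2/8$ and, if $j>1$, with $\eps<\alpha_j-\alpha_{j-1}$. The constants $K_1,K_2,K_3$ below do not depend on $\eps$. We divide the pairs $(i,l)$ into three classes.

(a) \emph{Pairs with $|\Phi_{il}|>\eps$.} By \eqref{RPhi}, these eventually have $|R_{il}|>\eps/2$ and $\Phi_{il}^2\le(1+o(1))R_{il}^2$. Apply \eqref{bessel} with threshold $\eps/2$ to $u=W_i$ and to $u=-W_i$. The sum of $\Phi_{il}^2$ over this class is at most $(2\Delta(1-\alpha)+o(1))Nn$.

(b) \emph{High pairs with $|\Phi_{il}|\le\eps$.} Fix a finite $(\Delta/3)$-net of the unitary group in the operator norm. For a high pair, some $O$ in the net has $\ip{X_iO}{X_l}\ge\alpha+2\Delta/3$. Also $\ip{X_iO}{C}\le a(X_i,C)=\alpha+o(1)$ by \eqref{aligned}. Thus $\ip{X_iO}{W_l}>\Delta/2$. By \eqref{bessel} with threshold $\Delta/2$, each $i$ has at most $K_1n$ high partners. So this class contributes at most $K_1\eps^2Nn$.

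(c) \emph{The other pairs.} Their affinity lies in $[\alpha-\eps,\alpha]$ and therefore equals $\alpha$. For $B=X_i^*X_l$ we get $\|B\|_*-\re\tr B=r|\Phi_{il}|\le\sigma^2/8$. Moreover,
\[
B=X_i^*C+C^*X_l-C^*C+W_i^*W_l ,
\]
and the first three terms are Hermitian by \eqref{aligned}. Hence $\|B_-\|_F\le\|W_i^*W_l\|_F$, and Lemma~\ref{lem:phase} gives
\[
\Phi_{il}^2\le\eps|\Phi_{il}|\le8\eps\sigma^{-1}\|W_i^*W_l\|_F^2 .
\]
Let $S=\sum_i\ip{W_i}{\cdot}\,W_i$. For any real linear contraction $L$,
\[
\sum_{i,l}\ip{LW_i}{W_l}^2=\tr(LSL^{\mathsf T}S)\le\|S\|_F^2=\|R\|_F^2 .
\]
By \eqref{coord}, $\sum_{i,l}\|W_i^*W_l\|_F^2\le mr^4\|R\|_F^2$. So this class contributes at most $K_2\eps\|R\|_F^2$.

\medskip
Since $\|R\|_F\le\|\Phi\|_F$ by \eqref{RPhi}, the three estimates give
\begin{equation}\label{frob}
(1-K_2\eps)\|R\|_F^2\le\big(2\Delta(1-\alpha)+K_1\eps^2+o(1)\big)Nn .
\end{equation}
By \eqref{effdim}, $\|R\|_F^2\ge(1-\alpha-o(1))^2N^2/D$. Combining the two and letting $\eps\to0$, we get $N\le(2\Delta/(1-\alpha)+o(1))Dn$, as claimed. \qed

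\subsection{Proof of Lemma~\ref{lem:int}}
Suppose that $N\ge c_0Dn$ along a subsequence. We must show that level $j$ is admissible, so we may assume $j<k$. Align the family and keep the notation of Section~\ref{subsec:step}. By Lemma~\ref{lem:step},
\[
N\asymp Dn\asymp D^{k+1-j},\qquad n_{j+2}\asymp N/D^2 .
\]
Write $\Phi=\Phi_1+\Phi_2$, where $\Phi_1$ keeps the entries of class (a). By Step 3 and \eqref{frob}, for each small fixed $\eps$ we eventually have
\begin{equation}\label{split}
\sum_{i,l}|(\Phi_1)_{il}|\le K_3\eps^{-1}Nn,\qquad \|\Phi_2\|_F^2\le K_3\eps Nn .
\end{equation}

The plan is to write most of the $W_i$ as sums of nearly orthogonal pieces of squared length $\Delta$, where each piece takes only about $D$ values.

We view $W$ as a function on $\cY$. For a partition $\cP$ of $\cY$, let $\Pi$ denote averaging over its cells. Call $\cP$ \emph{small} if it has at most $D^{1+o(1)}$ cells. Call it \emph{regular for $h$} if the average of $\lambda_{\max}(\Cov(h\mid Z))$ over the cells $Z$, weighted by size, tends to $0$. An estimate holds \emph{at typical members} if it holds uniformly outside a set of $o(N)$ members. If $\cP$ is regular for $h$, and $y$ is bounded and constant on cells, then Markov's inequality gives
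\begin{equation}\label{typical}
\ip{h}{y}=\ip{\Pi h}{y}+o(1)\qquad\text{at typical members.}
\end{equation}

\medskip\noindent\emph{Step 1: only two lengths are possible.}
Let $\nu$ be a sequence of probability vectors on $\cY$. We claim that
\begin{equation}\label{two}
\lambda_{\max}(\Cov_\nu W)\to0\ \text{ and }\ n_{j+2}\|\nu\|^2\to0\quad\Longrightarrow\quad
\operatorname{dist}\big(|\E_\nu W|^2,\{0,\Delta\}\big)\to0 .
\end{equation}
Let $M=\E_\nu X$, and draw $X,X'$ independently from $\nu$. By \eqref{cov}, $\E\|X^*X'-M^*M\|_F\to0$. Since $a(M,M)=|M|^2$, it follows that $a(X,X')-|M|^2\to0$ in probability. By $(\mathrm P_{j+2})$, the affinity lies in $\{\alpha_1,\ldots,\alpha_{j+1}\}$ with probability tending to $1$. So $|M|^2$ approaches this set. Finally, \eqref{aligned} gives $0\le|\E_\nu W|^2=|M|^2-\alpha+o(1)$, which proves \eqref{two}.

\medskip\noindent\emph{Step 2: decompositions.}
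A \emph{decomposition of order $s$} consists of small partitions $\cP_1,\ldots,\cP_s$, each regular for $W$, such that the functions $z_t=\Pi_tW$ satisfy
\begin{equation}\label{decomp}
|z_t|^2=\Delta+o(1),\qquad \ip{z_t}{z_{t'}}=o(1)\quad(t\ne t')\qquad\text{at typical members.}
\end{equation}
There is trivially one of order $0$. Given one of order $s$, put $V=W-\sum_tz_t$. By \eqref{typical}, $\ip{W}{z_t}=\Delta+o(1)$ at typical members, and so
\[
|V|^2=b+o(1)\quad\text{at typical members},\qquad\text{where } b=1-\alpha-s\Delta .
\]
In particular $b\ge0$. In Steps 3 and 4 we assume $b>0$ and construct a decomposition of order $s+1$.

\medskip\noindent\emph{Step 3: the remainder has popular directions.}
Fix $\gamma>0$. We claim that there is $c>0$ such that, eventually, every $\cY'\subset\cY$ with $|\cY'|\ge\gamma N$ has at least $cn$ members $l$ with $\ip{u}{V_l}>c$, for some unit vector $u$.

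The Gram matrix of the $V_i$ is $A\Phi A^{\mathsf T}$, where $A=(I-\sum_t\Pi_t)H$. The absolute row and column sums of $A$ are at most $2(s+1)$, and so is its operator norm. Let $G$, $G_1$ and $G_2$ be the restrictions to $\cY'\times\cY'$ of $A\Phi A^{\mathsf T}$, $A\Phi_1A^{\mathsf T}$ and $A\Phi_2A^{\mathsf T}$.

The matrix $G$ has rank at most $mrd=D$ and trace at least $(\gamma b-o(1))N$. Hence $\|G\|_F^2\ge c_1Nn$, where $c_1>0$ does not depend on $\eps$. By \eqref{split}, we can fix $\eps$ so small that $\|G_2\|_F\le\|G\|_F/2$. Then
\[
\sum_{i,l}G_{il}(G_1)_{il}\ge\|G\|_F^2-\|G\|_F\|G_2\|_F\ge c_1Nn/2 .
\]
Also by \eqref{split}, $\sum_{i,l}|(G_1)_{il}|=O(Nn)$. So for a small constant $c_2>0$, the entries with $|G_{il}|\le c_2$ contribute at most $c_1Nn/4$ to the sum above. The entries of $G$ and $G_1$ are bounded, so $\Omega(Nn)$ entries have $|G_{il}|>c_2$. Some row $i$ contains $\Omega(n)$ of these with the same sign. The claim follows with $u=\pm V_i/|V_i|$.

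\medskip\noindent\emph{Step 4: one more piece.}
Remove the sets supplied by Step 3, one at a time, until fewer than $\gamma N$ members are left over. Together with the leftover set, they form a partition into $O(D)$ cells. Refine each cell by Lemma~\ref{lem:part}, applied to a constant multiple of $h=(W,z_1,\ldots,z_s)$, with a parameter that tends to $0$ slowly. This gives a small partition $\cP$ that is regular for $W$ and for every $z_t$. Put $w=\Pi W$ and $\zeta_t=\Pi z_t$. By construction,
\begin{equation}\label{big}
\Big|w-\sum_t\zeta_t\Big|=|\Pi V|>c\qquad\text{outside the leftover set.}
\end{equation}

On a cell $Z$ of $\cP$ we have $\zeta_t=\E_\nu W$, where $\nu$ picks a uniform member $i$ of $Z$ and then a uniform member of the cell $Z_t(i)$ of $\cP_t$ that contains $i$. By the law of total covariance and by convexity,
\[
\Cov_\nu W=\Cov(z_t\mid Z)+\frac1{|Z|}\sum_{i\in Z}\Cov(W\mid Z_t(i)),\qquad
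\|\nu\|^2\le\frac1{|Z|}\sum_{i\in Z}\frac1{|Z_t(i)|}.
\]
Average over the cells $Z$, weighted by size. The average of $\lambda_{\max}(\Cov_\nu W)$ tends to $0$ by regularity. The average of $n_{j+2}\|\nu\|^2$ is at most $n_{j+2}D^{1+o(1)}/N$, which also tends to $0$. The same two facts hold for the uniform measure on $Z$, whose mean is $w$. By Markov's inequality and \eqref{two}, at typical members each of $|w|^2,|\zeta_1|^2,\ldots,|\zeta_s|^2$ is within $o(1)$ of $0$ or of $\Delta$.

Consider a typical member at which $|\zeta_t|^2=\Delta+o(1)$ for some $t$. By \eqref{typical}, $\ip{z_t}{\zeta_t}=\Delta+o(1)$, so $\zeta_t=z_t+o(1)$. By \eqref{typical} again,
\[
\ip{w}{\zeta_t}=\ip{W}{\zeta_t}+o(1)=\ip{W}{z_t}+o(1)=\Delta+o(1).
\]
Since $|w|^2\le\Delta+o(1)$, this forces $w=\zeta_t+o(1)=z_t+o(1)$. By \eqref{decomp}, this can happen for only one $t$, and the other $\zeta_{t'}$ are $o(1)$. Then $w-\sum_{t'}\zeta_{t'}=o(1)$, so the member lies in the leftover set by \eqref{big}.

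Thus, at typical members outside the leftover set, every $\zeta_t$ is $o(1)$. At these members $|w|^2=\Delta+o(1)$ by \eqref{big}, and $\ip{z_t}{w}=\ip{\zeta_t}{w}+o(1)=o(1)$ by \eqref{typical}. So $\cP_{s+1}=\cP$ satisfies \eqref{decomp} outside a set of $(\gamma+o(1))N$ members. This holds for every fixed $\gamma>0$. Letting $\gamma\to0$ slowly enough that the partitions remain small and regular, we obtain a decomposition of order $s+1$.

\medskip\noindent\emph{Step 5: conclusion.}
Each extension lowers $b$ by $\Delta$, and $b$ is never negative. The process must therefore stop at $b=0$, which shows that $s=(1-\alpha)/\Delta=q_j$ is an integer. At that point $W=z_1+\cdots+z_s+o(1)$ at typical members. The sum $z_1+\cdots+z_s$ takes at most $D^{s+o(1)}$ values, while $|W_i-W_l|^2\ge2-2\alpha_k$ for $i\ne l$. Hence $N\le D^{s+o(1)}$. Since $N\asymp D^{k+1-j}$, we get $s\ge k+1-j$, and level $j$ is admissible. \qed

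\subsection{Proof of Lemma~\ref{lem:pairs}}
There is nothing to prove unless $n_j\|\mu\|^2\le1$. In that case $(\mathrm P_{j+1})$ gives
\[
\eta:=\PP\big(a(X,X')>\alpha_j\big)\le n_{j+1}/n_j+o(1)\to0 .
\]
Note that $\eta>0$ because of the diagonal. Choose any frames, and apply Lemma~\ref{lem:part} to them with $\eps\to0$ so slowly that the number $L$ of cells satisfies $L\eta^{1/4}\to0$. Let $M(X)$ be the $\mu$-mean of the cell that contains $X$.

The cells of mass less than $\eta^{1/4}$ have total mass $o(1)$. On any other cell, $|M|^2$ is at most the expected affinity of two independent members of the cell, which is at most $\alpha_j+\sqrt\eta$. Moreover, \eqref{cov} gives
\[
\E\,\big|a(X,X')-a(M(X),X')\big|\le(mr^4\eps)^{1/2}\to0 .
\]
So there is a positive sequence $\delta\to0$ such that, with probability $1-o(1)$,
\[
|M(X)|^2\le\alpha_j+\delta,\qquad a(M(X),X')\ge a(X,X')-\delta,
\]
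and the same holds with $X$ and $X'$ interchanged. Call such pairs \emph{good}.

Fix $X$, and consider the members $X'$ for which $(X,X')$ is good and $a(X,X')\ge\alpha_j$. If there are any, each has a frame whose inner product with $M(X)$ is at least $\alpha_j-\delta$. By the Cauchy--Schwarz inequality, the mean of these frames has squared length at least
\[
\frac{\max\{\alpha_j-\delta,0\}^2}{\alpha_j+\delta}=\alpha_j-o(1).
\]
By $(\mathrm M_j)$, there are at most $(1+o(1))n_j$ such members, uniformly in $X$. The relation is symmetric and $\mu_i\mu_l\le(\mu_i^2+\mu_l^2)/2$. So the good pairs with affinity at least $\alpha_j$ have probability at most $(1+o(1))n_j\|\mu\|^2\le n_j\|\mu\|^2+o(1)$. The pairs that are not good add $o(1)$, and $(\mathrm P_j)$ follows. \qed

\appendix
\section{Proof of secondary lemmas}

\subsection{Proof of Lemma~\ref{lem:phase}}
Take a polar decomposition $B=OP$. After a unitary conjugation we may assume $P=\operatorname{diag}(p_1,\ldots,p_r)$, with each $p_a\in\{0\}\cup[\sigma,1]$. Put $T=B-P=(O-I)P$, and let $\omega_a=2-2\re O_{aa}$ be the squared length of the $a$-th column of $O-I$. Then $\tau=\frac12\sum_ap_a\omega_a$ and $\|T\|_F^2=\sum_ap_a^2\omega_a$, so
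\begin{equation}\label{Ttau}
2\sigma\tau\le\|T\|_F^2\le2\tau\le\sigma^2/4 .
\end{equation}

Write $T=T_++B_-$ with $T_+$ Hermitian. The identity $B^*B=P^2$ reads $PT+T^*P+T^*T=0$, that is,
\[
(p_a+p_b)(T_+)_{ab}=-(p_a-p_b)(B_-)_{ab}-(T^*T)_{ab}.
\]
If $p_a=p_b=0$, then columns $a$ and $b$ of $T$ vanish, and $(T_+)_{ab}=0$. Otherwise $p_a+p_b\ge\max\{\sigma,|p_a-p_b|\}$. Hence $\|T_+\|_F\le\|B_-\|_F+\|T\|_F^2/\sigma$. By \eqref{Ttau}, the last term is at most $\|T\|_F/2$, so $\|T\|_F\le4\|B_-\|_F$. The first inequality in \eqref{Ttau} now gives the claim. \qed

\subsection{Proof of Lemma~\ref{lem:part}}
Start from the trivial partition, and track the energy $\sum_Z\mu(Z)|\E(h\mid Z)|^2\in[0,1]$. While the conclusion fails, split each cell $Z$ according to whether $y=\ip{h-\E(h\mid Z)}{v}$ is positive, where $v$ is a unit top eigenvector of $\Cov(h\mid Z)$, with eigenvalue $\lambda_Z$.

Since $|y|\le2$, we have $\E(|y|\mid Z)\ge\lambda_Z/2$. The split raises the energy by $\mu(Z)$ times the mean squared displacement of the cell mean. The displacement along $v$ has mean absolute value $\E(|y|\mid Z)$, so the gain is at least $\mu(Z)\lambda_Z^2/4$. By convexity, the total gain in one round exceeds $\eps^2/4$. There are therefore at most $4/\eps^2$ rounds, and each at most doubles the number of cells. \qed

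\end{document}
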